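\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbf P}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\BR}{m^{\mathrm{BR}}}
\newcommand{\BMS}{m^{\mathrm{BMS}}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Limit laws for unipotent flows and Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a geometrically finite hyperbolic $3$-manifold with Zariski dense fundamental group and critical exponent $\delta\ge1$. We determine the order of growth and the limit distribution of the ergodic integrals of a one-parameter unipotent flow for the Burger-Roblin measure. When $\delta=1$ they grow like $\log T$ and obey the exponential law of Kallianpur and Robbins. When $\delta>1$ they grow like $T^{\delta-1}$. We prove the corresponding theorem for convex cocompact manifolds of every dimension.
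\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about the amount of time that a unipotent orbit spends in a bounded part of a hyperbolic manifold of infinite volume. Mohammadi and Oh \cite{MO} proved that on a convex cocompact $3$-manifold with critical exponent $\delta>1$, the unipotent flow is ergodic for the Burger-Roblin measure. Ergodicity compares the times spent in two sets, but does not say how large either of them is. We find their size and their limit law in the whole range $\delta\ge1$ in which the flow is recurrent. At $\delta=1$ the answer is the same as for planar Brownian motion.

\medskip
Let $G=\mathrm{PSL}_2(\C)$, let $\G<G$ be a torsion-free, Zariski dense, geometrically finite subgroup, and let $X=\G\backslash G$ be the frame bundle of $\G\backslash\bH^3$. Put
$$N=\{n_z=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right):z\in\C\},\qquad U=\{u_t=n_t:t\in\R\}.$$

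\noindent{\bf Burger-Roblin measure.} The Patterson-Sullivan (PS) density gives a measure $\nu_x$ on each horosphere $xN\simeq\C$. The Bowen-Margulis-Sullivan measure $\BMS$ and the Burger-Roblin measure $\BR$ have the same measure transverse to the $N$-orbits. Along these orbits they are given by $\nu_x$ and by Lebesgue measure respectively. We normalize the PS density so that $|\BMS|=1$, and set
$$\Theta=\int_X\nu_x(B(0,1))\,d\BMS(x).$$

Maucourant and Schapira \cite{MS} extended the theorem of \cite{MO} to all Zariski dense groups with finite BMS measure, in all dimensions. They also showed that almost every $U$-orbit diverges if $\delta<1$. For convex cocompact groups at the critical value of $\delta$, Dufloux \cite{Du} proved recurrence and left ergodicity open.

Our main result is the following. Here $E_1,E_2$ denote independent exponential random variables of mean one.

\begin{thm}\label{main}
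Let $\delta\ge1$. The $U$-flow on $(X,\BR)$ is conservative and ergodic. Let $f\in L^1(\BR)$, and let $x$ be distributed according to any probability measure which is absolutely continuous with respect to $\BR$. Then the following hold in distribution as $T\to\infty$.
\begin{enumerate}
\item If $\delta=1$, then
$$\frac1{\log T}\left(\int_0^Tf(xu_t)\,dt,\ \int_{-T}^0f(xu_t)\,dt\right)\longrightarrow\frac{\Theta}{2\pi}\,\BR(f)\cdot(E_1,E_2).$$
\item If $\delta>1$, then
$$\frac1{T^{\delta-1}}\int_{-T}^Tf(xu_t)\,dt\longrightarrow\BR(f)\cdot Y,$$
where $Y\in(0,\infty)$ is the mass of $[-1,1]$ for the slice of $\nu_y$ along $\R$, and $y$ has law $\BMS$.
\end{enumerate}
\end{thm}

We prove a statement in all dimensions. Let $d\ge2$ and $G=\operatorname{Isom}^+(\bH^{d+1})$, so that $N\simeq\R^d$. Let $U\simeq\R^k$ be a connected subgroup of $N$ with $1\le k\le d-1$, and let $q=d-k$ be its codimension. Write
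$$S_Tf(x)=\int_{u\in\R^k,\ |u|\le T}f(xn_u)\,du,\qquad c_\G=\frac{q\,\Theta\,|\mathbb S^{k-1}|}{2\,|\mathbb S^{d-1}|}.$$

\begin{thm}\label{general}
Let $\G<G$ be torsion-free, discrete and Zariski dense. In each of the following cases, $U$ is conservative and ergodic for $\BR$, and the stated convergence holds in distribution for $f$ and $x$ as in Theorem \ref{main}.
\begin{enumerate}
\item Suppose that $\delta=q$, and that $\G$ is convex cocompact or, more generally, geometrically finite with all cusps of rank $q$. Then
$$S_Tf/\log T\longrightarrow c_\G\,\BR(f)\,(E_1+E_2).$$
If $k=1$, the integrals over $[0,T]$ and $[-T,0]$, divided by $\log T$, converge jointly to $c_\G\BR(f)(E_1,E_2)$.
\item Suppose that $\delta>q$ and that $\BMS$ is finite. Then
$$S_Tf/T^{\delta-q}\longrightarrow\BR(f)\,Y,$$
with $Y\in(0,\infty)$ as in Proposition \ref{super}.
\end{enumerate}
\end{thm}

A cusp of rank two forces $\delta>1$, so Theorem \ref{main} is the case $d=2$.

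\begin{remark}
Since $\BR$ is infinite unless $\G$ is a lattice, no normalization gives almost everywhere convergence to $\BR(f)$ in Theorem \ref{main} \cite[Section 2.4]{Aa}. We obtain no rate of convergence. For $d\ge3$ and $\delta=q$ we do not treat cusps of rank different from $q$.
\end{remark}

Part (1) of the next corollary is weak rational ergodicity in the sense of Aaronson. Part (2) shows that the window theorem, on which the proof in \cite{MO} rests, fails at $\delta=1$.

\begin{cor}\label{cor}
In the setting of Theorem \ref{main}, let $\delta=1$.
\begin{enumerate}
\item For all bounded Borel sets $B_1,B_2\subset X$,
$$\frac1{\log T}\int_0^T\BR(B_1\cap B_2u_{-t})\,dt\longrightarrow\frac\Theta{2\pi}\BR(B_1)\BR(B_2).$$
\item If $0<r<1$, $f\in L^1(\BR)$ and $\BR(f)\neq0$, then $S_{rT}f/S_Tf\to1$ in measure on every set of finite measure.
\end{enumerate}
\end{cor}

\medskip
We now describe the proof. The case $\delta>q$ is short. It combines ergodicity with Marstrand's projection theorem and with renormalization by the frame flow, much as one does for horocycles on surfaces (cf.\ \cite{MS2}). Nearly all of the paper concerns $\delta=q$.

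The exponential law of \cite{KR} is usually derived by the method of Darling and Kac, which needs a Markov property or pointwise control of a transfer operator \cite[Section 3.6]{Aa}. We have neither. Instead we use the frame flow to turn $S_Tf$, for $T=2^n$, into the number $F_n(\ell)$ of pieces of the limit set of size $2^{-n}$ met by a $k$-plane $\ell\subset\R^d$. As $n$ increases, $F_n$ resembles the population of a critical branching process. For random Cantor sets this analogy is the basis of the work on Favard length by Peres and Solomyak \cite{PS} and by Chang, Shmerkin and Suomala \cite{CSS}. Yaglom's theorem suggests that the size-biased law of $F_n/n$ tends to a multiple of $E_1+E_2$.

The limit set is not random, and the descendants of different pieces are not independent. We prove two substitutes for independence. The first is that the local variance of the increments of $F_n$ is a constant multiple of $F_n$ (Proposition \ref{var}). This uses exponential mixing of the frame flow \cite{SW,LPS}. The second is a Lindeberg condition: the variance is not carried by rare large jumps (Proposition \ref{lind}). Rotating a plane about one piece moves it across any distant piece, and this makes the pieces pairwise independent. Pairwise independence excludes large jumps only when there are few pieces. We therefore first show that $F_n\ge n^{1-o(1)}$ typically, which allows us to collect the pieces into a small number of large families.

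These two facts lead to Feller's equation for the Laplace transform of $F_n$, and so to the limit law for one test function. In particular the flow is conservative. A short rotation argument then gives ergodicity, and the ratio ergodic theorem extends the limit law to all $f$.

\section{BMS and BR measures}
We use the upper half-space model of $\bH^{d+1}$ with base point $o=(0,1)$. On the boundary $\R^d\cup\{\infty\}$, let $n_z(w)=w+z$ and $a_r(w)=rw$ for $r>0$. Put $A=\{a_r\}$ and $M=\mathrm{SO}(d)$, with Haar probability measure $dm$. After conjugating by $M$, we have $\R^d=\R^k\oplus\R^q$ and $U=\{n_u:u\in\R^k\}$. We write $z=(z_U,\pi z)$ in this decomposition, and $\pi_m=\pi\circ m^{-1}$.

The letters $C$ and $\e$ denote positive constants which may change from line to line. These, and the constants implied by $\lesssim$ and $\asymp$, depend only on $\G$ and on choices that are fixed once and for all. The norm $\|\cdot\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant.

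\subsection{Measures on horospheres}
We refer to \cite{Ro} and \cite[Section 2]{MO} for the constructions. Let $\Lambda$ be the limit set and $\{\mu_p:p\in\bH^{d+1}\}$ the PS density. For $x=\G g$, set
$$\Lambda_x=g^{-1}\Lambda\cap\R^d,\qquad d\nu_x(z)=(1+|z|^2)^\delta\,d(g^{-1}_*\mu_{go})(z).$$
The measure $\nu_x$ has no atoms. Conformality gives
\begin{equation}\label{equiv}
\nu_{xg}(\psi)=\int\psi(g^{-1}z)\,|(g^{-1})'(z)|^\delta\,d\nu_x(z)\qquad(g\in G).
\end{equation}
We mostly use this for the similarities $g=n_za_rm$. The probability measure $\BMS$ is $AM$-invariant, and its support is $\Omega=\{\G g:g(0),g(\infty)\in\Lambda\}$. The measure $\BR$ is $NM$-invariant.

The lifts of $\BMS$ and $\BR$ to $G$ are obtained by integrating $\nu_x$ and Lebesgue measure against one $\G$-invariant measure on $G/N$. Fubini's theorem on each $N$-orbit therefore gives, for Borel $H\ge0$ on $X\times\R^d$,
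\begin{align}
\iint H(x,z)\,d\nu_x(z)\,d\BMS(x)&=\iint H(xn_z,-z)\,d\nu_x(z)\,d\BMS(x),\label{palm1}\\
\iint H(x,z)\,d\nu_x(z)\,d\BR(x)&=\iint H(xn_w,-w)\,dw\,d\BMS(x).\label{palm2}
\end{align}
By \eqref{palm1} and $M$-invariance,
\begin{equation}\label{mix}
\BMS(f)=\int_X\int_{|z|\le1}\int_Mf(xn_zm)\,dm\,\frac{d\nu_x(z)}{\nu_x(B(z,1))}\,d\BMS(x),
\end{equation}
where balls are closed.

\subsection{Ergodic properties}
We use the following results.

\begin{thm}\label{known}
Let $\G$ be Zariski dense, with $|\BMS|=1$.
\begin{enumerate}
\item \cite{Wi} The measure $\BR$ is $N$-ergodic.
\item \cite{MS} If $\delta>q$, then $\BR$ is $U$-ergodic.
\item (Ledrappier; see \cite{MS}) The lower local dimension of $\mu_o$ is at least $\delta$ almost everywhere.
\item (\cite{SW} without cusps, \cite{LPS} with cusps) If $\G$ is geometrically finite, then for bounded Lipschitz functions $f_1,f_2$ and $0<r\le1$,
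$$\int f_1(xa_r)f_2(x)\,d\BMS=\BMS(f_1)\BMS(f_2)+O(r^\e\|f_1\|_{\Lip}\|f_2\|_{\Lip}).$$
\end{enumerate}
\end{thm}

\section{PS density and its pair correlation when $\delta=q$}
In Sections 3--5, $\G$ is as in Theorem \ref{general}(1). We fix $x\in\Omega$ and write $\nu=\nu_x$. All constants are independent of $x$.

\subsection{Cubes}
Since every cusp has rank $\delta$, the shadow lemma \cite{Su,SV} says that $\mu_o$ is Ahlfors $q$-regular. M\"obius maps sending a point of $\Lambda$ to infinity preserve regularity with uniform constants. Hence
\begin{equation}\label{reg}
\nu(B(z,r))\asymp r^q\qquad(z\in\Lambda_x,\ r>0).
\end{equation}
The mean measure $\bar\nu=\int\nu_y\,d\BMS(y)$ is rotation invariant and homogeneous of degree $q$ by \eqref{equiv}, so
\begin{equation}\label{mean}
d\bar\nu(v)=q\,\Theta\,|\mathbb S^{d-1}|^{-1}|v|^{-k}\,dv.
\end{equation}

By \eqref{reg} and David's construction \cite[Appendix I]{Da}, there are nested Borel partitions of $\Lambda_x$, indexed by $j\in\mathbb Z$, into \emph{cubes of level $j$}. Each such cube $P$ satisfies $\operatorname{diam}P\lesssim2^{-j}$ and $\nu(P)\asymp2^{-qj}$, and has a small boundary:
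\begin{equation}\label{bdry}
\nu\{z\in P:\operatorname{dist}(z,\Lambda_x\setminus P)\le\eta2^{-j}\}\lesssim\eta^\e\nu(P)\qquad(\eta>0).
\end{equation}
We pick a point $z_P\in P$ and write $\nu_P=\nu|_P$. Replacing $x$ by $xn_{z_P}a_{2^{-j}}\in\Omega$ turns $P$ into a cube of level $0$ containing the origin.

Fix a $\G$-invariant family of disjoint horoballs at the parabolic fixed points. For $y\in X$, let $\hgt(y)$ be the exponential of the depth of the base point of $y$ in these horoballs, with $\hgt(y)=1$ outside them. For a cube $P$ of level $j$, put
$$\fh(P)=\hgt(xn_{z_P}a_{2^{-j}})^{1/4}.$$
In the convex cocompact case $\fh\equiv1$, and the next lemma is not needed.

\begin{lem}\label{height}
If $P$ runs over the subcubes of $Q$ of a given level, then $\sum_P\nu(P)\fh(P)\lesssim\nu(Q)\fh(Q)$.
\end{lem}

\begin{proof}
Let $Q$ have level $0$, and put $H_0=\fh(Q)^4$. It suffices to show, for $r\le1$ and $H\ge CH_0$, that
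$$\nu\{z\in Q:\hgt(xn_za_r)\ge H\}\lesssim(H_0/H)^{q/2}.$$
For $z$ in this set, the point $(z,r)$ lies in one of the horoballs, and $(z,1)$ has height $\asymp H_0$. So the horoball is not based at $\infty$. If it is based at $p$ and has Euclidean diameter $\rho$, the height of $(z,r)$ is $\rho r/(|z-p|^2+r^2)$. Comparing with $(z,1)$ gives $|z-p|\le1$ and $\rho\lesssim H_0$. Moreover $z\in B(p,\sqrt{\rho r/H})$.

The balls $B(p,\sqrt{\rho r}/2)$ of these horoballs are disjoint, since they lie in the sections of the horoballs at Euclidean height $r$. They lie within distance $O(\sqrt{H_0})$ of $Q$, and their centers are in $\Lambda_x$. The claim follows from \eqref{reg}.
\end{proof}

\subsection{Pair correlation and Fourier decay}
Exponential mixing is used only through the following lemma.

\begin{lem}\label{pair}
Let $P$ be a cube of level $j$, let $r\le2^{-j}$ and $R\ge1$, and let $\psi$ be a Lipschitz function supported in $B(0,R)\subset\R^d$. Then
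$$\frac{1}{r^q\nu(P)}\int_P\int_P\psi\Big(\frac{z'-z}r\Big)d\nu(z')d\nu(z)=\bar\nu(\psi)+O\big(R^C(2^jr)^\e\fh(P)^{1/2}\|\psi\|_{\Lip}\big).$$
\end{lem}

\begin{proof}
We may assume that $j=0$, $z_P=0$ and $\|\psi\|_{\Lip}=1$. By \eqref{equiv} and \eqref{reg}, the function $f(y)=\nu_y(\psi)$ has Lipschitz norm $O(R^C)$ on the unit neighborhood of $\Omega$; we cut it off outside. We have $\BMS(f)=\bar\nu(\psi)$ and $f(xn_za_r)=r^{-q}\int\psi((z'-z)/r)\,d\nu(z')$ for $z\in\Lambda_x$.

For a Lipschitz function $\zeta$ supported in a ball $B(0,C)$, Margulis' thickening argument gives
\begin{equation}\label{thick}
\int\zeta(z)f(xn_za_r)\,d\nu(z)=\nu(\zeta)\BMS(f)+O\big(\hgt(x)^Cr^\e\|\zeta\|_{\Lip}\|f\|_{\Lip}\big).
\end{equation}
Indeed, extend $\zeta$ to an $\eta$-neighborhood of $xN$ by a bump function of transverse mass one in the directions of $AM$ and of the horospherical group opposite to $N$. These directions are not expanded by $a_r$, and by \eqref{equiv} the holonomy between nearby horospheres distorts $\nu$ by a factor $1+O(\eta)$. So the left side is a correlation for $\BMS$, up to $O(\eta\|\zeta\|_{\Lip}\|f\|_{\Lip})$. The extended function has Lipschitz norm $O((\hgt(x)/\eta)^C\|\zeta\|_{\Lip})$ on $X$, by regularity of the PS measure and because the injectivity radius at $x$ is $\gtrsim\hgt(x)^{-1}$. Now apply Theorem \ref{known}(4), with $\eta$ a small power of $r$.

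By \eqref{bdry}, $\one_P$ is within $O(\eta^\e)$ in $L^1(\nu)$ of a function of Lipschitz norm $O(1/\eta)$. So \eqref{thick} holds for $\one_P$, with error $O(\hgt(x)^CR^Cr^\e)$. By \eqref{bdry} again, the pairs with $z'\notin P$ contribute $O(R^q(Rr)^\e)$. Finally, the total error is also trivially $O(R^q)$. A weighted geometric mean of the two bounds reduces the power of $\hgt(x)$ to $1/8$.
\end{proof}

Polynomial Fourier decay of PS measures is known; see \cite{BD,LNP,BKS}. We need it uniformly over cubes, and this follows quickly from Lemma \ref{pair}.

\begin{lem}\label{fourier}
For a cube $P$ of level $j$ and $\xi\in\R^d$,
$$|\widehat{\nu_P}(\xi)|\lesssim\nu(P)\,\fh(P)^{1/2}(1+2^{-j}|\xi|)^{-\e}.$$
\end{lem}

\begin{proof}
Let $j=0$ and $|\xi|\ge1$. Let $\beta$ be an even smooth probability density on the unit ball of $\R^d$. The convolution of $e^{i\xi\cdot z}\nu_P$ with $r^{-d}\beta(\cdot/r)$ is supported in a set of volume $O(r^{d-q})$. By the Cauchy-Schwarz inequality,
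$$|\widehat{\nu_P}(\xi)|^2\lesssim r^{-q}\int_P\int_P\psi\Big(\frac{z'-z}r\Big)d\nu\,d\nu,\qquad\psi(v)=e^{ir\xi\cdot v}(\beta*\beta)(v).$$
Since $k\le d-1$, \eqref{mean} gives $|\bar\nu(\psi)|\lesssim|r\xi|^{-1/2}$. Apply Lemma \ref{pair}, with $|r\xi|$ a small positive power of $|\xi|$.
\end{proof}

\section{Energy estimate and local variance for the projections}
In Sections 4 and 5, $Q$ is a cube of level $0$, and all other cubes are contained in $Q$.

\subsection{Projections of the PS measure}
A pair $\ell=(m,s)\in M\times\R^q$ represents the $k$-plane $\{z:\pi_mz=s\}$. We use the measure $d\ell=dm\,ds$, and convolutions of functions of $\ell$ are taken in $s$. For a kernel $\psi$ on $\R^q$ and a cube $P$, put
$$\psi_t(s)=2^{qt}\psi(2^ts),\qquad\psi[P](m,s)=\int_P\psi(s-\pi_mz)\,d\nu(z).$$
Let $\phi$ be the probability density proportional to $(1+|s|^2)^{-q-3}$. For $t'\ge t$,
\begin{equation}\label{phi}
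\begin{gathered}
|\nabla\phi_t|\lesssim2^t\phi_t,\qquad\phi_t(s+y)\lesssim(1+2^t|y|)^C\phi_t(s),\qquad\phi_t*\phi_{t'}\asymp\phi_t,\\
\phi_{t'}\le2^{q(t'-t)}\phi_t,\qquad\phi_{t'}(s)\lesssim\phi_t(s)\ \text{ if }|s|\ge2^{-t}.
\end{gathered}
\end{equation}
Our counting function is
$$F_t^P=\phi_t[P].$$
Let $\bP_P$ be the image of $dm\,d\nu_P(z)$ under $(m,z)\mapsto(m,\pi_mz)$, so that $F_t^P\,d\ell=\bP_P*\phi_t$. We omit $P$ from the notation when $P=Q$.

Because $\delta=q$, rescaling does not change the values of the counting function. So each integral estimate for $Q$ also holds for a cube $P$ of level $j$, with $t-j$ in place of $t$ and with the bound multiplied by $\nu(P)$.

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By \eqref{phi}, the functions $\chi(F_t^P/J)$ and $e^{-F_t^P/J}$ are $O(2^t)$-Lipschitz in $s$, uniformly in $P$ and $J>0$.

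For $e\in\R^d$, the set $\{m:|\pi_me|\le r\}$ has measure $O((r/|e|)^q)$. So whenever $|\psi|\lesssim(1+|s|)^{-q-1}$, we have for $t\ge0$
\begin{equation}\label{trans}
\int_M|\psi_t(\pi_me)|\,dm\lesssim\min(2^{qt},|e|^{-q}),\qquad\int|\psi_t|[Q]\,d\bP\lesssim t+1.
\end{equation}
In particular $\bP(F_t>J)\lesssim(t+1)/J$.

\begin{lem}\label{energy}
For integers $t'>t\ge0$ we have $\|F_t\|_2^2\lesssim t+1$ and $\|F_{t'}-F_t\|_2^2\lesssim t'-t$. If $H$ is a bounded $K$-Lipschitz function on $[0,\infty)$, then
$$\int H(F_t)(F_{t'}-F_t)\,d\ell=O(K),\qquad\int H(F_t)\,d\bP=\int H(F_t)F_t\,d\ell+O(K).$$
\end{lem}

\begin{proof}
For $j\ge0$,
$$\int_{\xi\in\R^d,\,|\xi|\le2^{j+1}}|\widehat{\nu_Q}|^2\,d\xi\lesssim2^{jd}\int_Q\nu(B(z,2^{-j}))\,d\nu\lesssim2^{jk}.$$
Averaging over $M$ turns Lebesgue measure on $\R^q$ into a multiple of $|\xi|^{-k}d\xi$ on $\R^d$. So Plancherel's theorem gives
$$\|\psi[Q]\|_2^2\lesssim\sum_{j\in\mathbb Z}\min(1,2^{qj})\sup_{2^j\le|\xi|\le2^{j+1}}|\hat\psi(\xi)|^2.$$
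For $\psi=\phi_{t'}-\phi_t$ we have $|\hat\psi(\xi)|\lesssim\min(4^{-t}|\xi|^2,1,2^{t'}/|\xi|)$. The first two bounds follow, and so do
$$\|\nabla_sF_t\|_2\lesssim2^t,\qquad\||\nabla_s|^{-1}(F_{t'}-F_t)\|_2\lesssim2^{-t}.$$
These give the third bound by duality. Letting $t'\to\infty$ gives the fourth.
\end{proof}

\subsection{Independence of two distant cubes}
For $e\ne0$, let $\sigma_e$ be the Haar probability measure of $M$ conditioned on $\pi_me=0$. It depends only on the direction of $e$, and $\sigma_{me}=m_*\sigma_e$. Put $\gamma=|\mathbb S^{k-1}|/|\mathbb S^{d-1}|$. Gradients below are understood as local Lipschitz constants.

\begin{lem}\label{freeze}
Let $0<\rho\le D=|e|$, and suppose that $\Xi(m,y)$ satisfies $|\Xi|+|\nabla_m\Xi|\le K(1+|y|/\rho)^{-q-2}$ on $M\times\R^q$. Then
$$\int_M\Xi(m,\pi_me)\,dm=\frac\gamma{D^q}\iint\Xi(m,y)\,dy\,d\sigma_e(m)+O\big(K(\rho/D)^{q+1}\big).$$
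\end{lem}

\begin{proof}
The range $|y|>D/2$ contributes an admissible error to both sides. On $|y|\le D/2$, the variable $y=\pi_me$ has density
$$\gamma D^{-q}(1-|y|^2/D^2)^{(k-2)/2}=\gamma D^{-q}(1+O(|y|/D)).$$
The conditional law of $m$ given $y$ is the image of $\sigma_e$ under a map which moves points by $O(|y|/D)$: compose $m$ with a rotation in the plane spanned by $m^{-1}e$ and $y$. Integrating these errors in $y$ gives the lemma.
\end{proof}

Call a function $f$ of $\ell$ \emph{$K$-localized} on a cube $P$ of level $j$ if $\tilde f(m,s)=f(m,\pi_mz_P+s)$ satisfies $|\tilde f|+|\nabla_m\tilde f|\le K\phi(2^js)$.

\begin{cor}\label{indep}
For each cube $P$ of level $j$, let $f_P$ be $K$-localized on $P$. Let $h\ge0$, and write $e=z_{P'}-z_P$. Then
$$\sum_{P,P':\,|e|\ge2^{h-j}}\left|\int f_Pf_{P'}\,d\ell-\frac\gamma{|e|^q}\int\Big(\int f_P\,ds\Big)\Big(\int f_{P'}\,ds\Big)d\sigma_e\right|\lesssim K^22^{-h}.$$
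\end{cor}

\begin{proof}
Apply Lemma \ref{freeze} to $\Xi(m,y)=\int\tilde f_P(m,s)\tilde f_{P'}(m,s-y)\,ds$, with $\rho=2^{-j}$. The error for one pair is $O(K^22^{-qj}(2^j|e|)^{-q-1})$. Sum these using \eqref{reg}.
\end{proof}

\subsection{Key lemma on the correlation of the projections}
Call a kernel $\kappa$ on $\R^q$ \emph{admissible} if $\int\kappa=0$, and if $\kappa$ and its derivatives of order at most $q+1$ are $O((1+|s|)^{-q-3})$. For such $\kappa$ define
\begin{equation}\label{ck}
c(\kappa)=\lim_{R=2^i\to\infty}\int\kappa(\pi v)\,\chi(|v|/R)\,d\bar\nu(v).
\end{equation}
By \eqref{mean}, the integrals for $2R$ and $R$ differ by $\int\kappa(s)H(s/R)\,ds$, where $H$ is a fixed smooth function of compact support with
$$H(0)=2b,\qquad b:=c_\G\log2.$$
Since $\int\kappa=0$, the limit exists, is $O(1)$, and is attained with error $O(1/R)$. The homogeneity of $\bar\nu$ gives $c(\kappa_j)=c(\kappa)$. For $\Phi=\phi*\phi$, it also gives
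\begin{equation}\label{twob}
c(\Phi_1-\Phi_0)=\lim_{R\to\infty}\int\Phi(s)H(s/R)\,ds=2b.
\end{equation}

\begin{lem}[Key Lemma]\label{key}
Let $\kappa$ be admissible and let $1\le h\le j$. Put
$$I(P,P';m)=\int_P\int_{P'}\kappa_j(\pi_m(z'-z))\,d\nu(z')\,d\nu(z).$$
Then, summing over cubes $P,P'$ of level $j-h$,
$$\sum_{P,P'}\int_M\big|I(P,P';m)-\one_{P=P'}\,c(\kappa)\nu(P)\big|\,dm\lesssim j\,2^{-\e h}\fh(Q).$$
\end{lem}

\begin{proof}
By \eqref{trans} we may assume that $h$ is large. Let $R=4^{\lfloor\e_1h\rfloor}$ and $i=\lfloor\e_2h\rfloor$, where $\e_1$ is a small constant and $\e_2$ is small in terms of $\e_1$. Split the integral defining $I$ into a near part, with the weight $\chi(2^j|z'-z|/R)$, and a far part.

\smallskip\noindent{\bf The near part.} For $P=P'$, apply Lemma \ref{pair} with $r=2^{-j}$ and $\psi(v)=\kappa(\pi_mv)\chi(|v|/R)$. For every $m$, the near part equals
$$\nu(P)\big(c(\kappa)+O(R^{-1}+R^C2^{-\e h}\fh(P))\big).$$
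By \eqref{bdry}, the near parts with $P\ne P'$ have total size $O(R^q(R2^{-h})^\e)$. By Lemma \ref{height}, all these errors are acceptable if $\e_1$ is small.

\smallskip\noindent{\bf The far part.} Subdivide into cubes $p,p'$ of level $j-i$, and put $\rho=2^{i-j}$ and $e=z_{p'}-z_p$. By \eqref{trans}, replacing the weight on $p\times p'$ by its value at $(z_p,z_{p'})$ costs $O(j2^i/R)$ in total. It remains to bound
\begin{equation}\label{far}
\sum_{p,p':\,|e|\ge R2^{-j}}\int_M|I(p,p';m)|\,dm.
\end{equation}
We have $I(p,p';m)=\Xi(m,\pi_me)$, where
$$\Xi(m,y)=\int_p\int_{p'}\kappa_j\big(y+\pi_m(z'-z_{p'})-\pi_m(z-z_p)\big)\,d\nu(z')\,d\nu(z).$$
Lemma \ref{freeze} applies to $|\Xi|$ with $K\lesssim2^{Ci}\rho^{-q}\nu(p)\nu(p')$. So \eqref{far} equals
\begin{equation}\label{far2}
\sum_{p,p'}\frac\gamma{|e|^q}\int\|\Xi(m,\cdot)\|_1\,d\sigma_e(m)+O(2^{Ci}/R).
\end{equation}

The Fourier transform of $\Xi(m,\cdot)$ at $\xi\in\R^q$ has modulus $|\hat\kappa(2^{-j}\xi)\,\widehat{\nu_p}(m\xi)\,\widehat{\nu_{p'}}(m\xi)|$. Since $|\hat\kappa(\xi)|\lesssim\min(|\xi|,|\xi|^{-q-1})$, Lemma \ref{fourier} gives
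$$|\hat\kappa(2^{-j}\xi)\,\widehat{\nu_p}(m\xi)|\lesssim2^{-\e i}\,\fh(p)^{1/2}\,\nu(p)\,(1+2^{-j}|\xi|)^{-q}.$$
Put $V_{p'}(m)=\int_{p'}\int_{p'}\phi_j(\pi_m(z'-z))\,d\nu\,d\nu$. For $j'\ge j$, the integral of $|\widehat{\nu_{p'}}(m\xi)|^2$ over $|\xi|\le2^{j'}$ is bounded by a constant times the same expression with $\phi_{j'}$. By \eqref{phi} it is therefore $O(2^{q(j'-j)}V_{p'}(m))$. Hence
$$\|\Xi(m,\cdot)\|_2\lesssim2^{-\e i}\fh(p)^{1/2}\nu(p)V_{p'}(m)^{1/2}.$$
The integral of $|\Xi|$ over $|y|>C\rho$ is $O(2^{-i}\nu(p)\nu(p'))$. On $|y|\le C\rho$ we use the Cauchy-Schwarz inequality and $\rho^q\asymp\nu(p')$. This gives
\begin{equation}\label{L1}
\|\Xi(m,\cdot)\|_1\lesssim2^{-\e i}\fh(p)^{1/2}\nu(p)\big(\nu(p')+V_{p'}(m)\big).
\end{equation}

Now group the cubes $p'$ into cubes $P_1$ of level $j-\frac12\log_2R$. Apply Lemma \ref{pair} to $P_1$, with $r=2^{-j}$ and $\psi(v)=\phi(\pi_mv)\chi(|v|/(C2^i))$. We have $\bar\nu(\psi)\lesssim i$. So, if $\e_2$ is small,
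\begin{equation}\label{V}
\sum_{p'\subset P_1}V_{p'}(m)\lesssim i\,\fh(P_1)^{1/2}\nu(P_1)\qquad\text{for every }m.
\end{equation}
Fix $p$, and let $p'$ run through the subcubes of $P_1$ that occur in \eqref{far}. Then $|e|$ varies by a bounded factor, and the direction of $e$ varies by $O(R^{-1/2})=O(2^{-i})$. By \eqref{phi}, a rotation of this size changes $V_{p'}$ by a bounded factor. After inserting \eqref{L1} in \eqref{far2}, we may thus use a single measure $\sigma_e$ for all these $p'$, and apply \eqref{V}. The sum in \eqref{far2} is then
$$\lesssim i2^{-\e i}\sum_{p,P_1}\frac{\nu(p)\nu(P_1)(\fh(p)+\fh(P_1))}{|z_p-z_{P_1}|^q}\lesssim j\,i\,2^{-\e i}\fh(Q).$$
The last step uses \eqref{reg} and Lemma \ref{height}, since all the distances which occur are at least $2^{-j}$.
\end{proof}

\begin{prop}\label{var}
Let $t\ge0$, $h\ge2$ and $n\ge t+h$ be integers. Let $\psi=\sum_{j=t+h}^n(\psi^{(j)})_j$ with each $\psi^{(j)}$ admissible, and put $\check\psi(s)=\psi(-s)$. Partition $Q$ into cubes $P$ of level at most $t$. For each $P$, let $g_P(m,s)\in[0,1]$ be Borel and $O(2^t)$-Lipschitz in $s$. Then
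$$\int\Big(\sum_Pg_P\,\psi[P]\Big)^2d\ell=c(\psi*\check\psi)\sum_P\int g_P^2\,d\bP_P+O(n^32^{-\e h}\fh(Q)).$$
\end{prop}

\begin{proof}
Write $g_z=g_P$ for $z\in P$. The left side is the integral of
$$(g_zg_{z'})(m,s)\,\psi(s-\pi_mz)\,\psi(s-\pi_mz')$$
against $ds\,dm\,d\nu_Q(z)\,d\nu_Q(z')$. Let $p$ be the cube of level $t+\lfloor h/2\rfloor$ containing $z$. Replace $g_zg_{z'}$ by its value at $s=\pi_mz_p$. For each $j\ge t+h$, the change in this factor is $O(2^{-h/2}(1+2^j|s-\pi_mz|))$. Expanding both copies of $\psi$ and using \eqref{trans}, we see that the total error is $O(n^32^{-h/2})$.

The integral in $s$ is now $(\psi*\check\psi)(\pi_m(z'-z))$. The kernel $\psi*\check\psi$ is a sum of at most $n^2$ kernels $\kappa_j$ with $\kappa$ admissible and $t+h\le j\le n$. For each $m$, the remaining weight is constant on products of two cubes of level $t+\lfloor h/2\rfloor$. Up to the allowed error, Lemma \ref{key} therefore gives
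$$c(\psi*\check\psi)\sum_p\nu(p)\int g_{z_p}^2(m,\pi_mz_p)\,dm.$$
This differs from the stated main term by $O(n^22^{-h/2})$.
\end{proof}

\section{Yaglom theorem for the projections}
The aim of this section is the following theorem.

\begin{thm}\label{yaglom}
Under the probability measure $F_n\,d\ell/\nu(Q)$, the random variable $F_n/n$ converges in distribution to $b(E_1+E_2)$.
\end{thm}

\subsection{A priori bounds}

\begin{lem}\label{tail}
For $t\ge0$ and $J\ge1$, we have $\int_{F_t>J}F_t^2\,d\ell\lesssim(t+1)^4J^{-\e}\fh(Q)$.
\end{lem}

\begin{proof}
We may assume that $J$ is large. Choose a $C^2$ function $H$ with $H=0$ on $[0,J/4]$, $0\le H''\le1$, and $H''=1$ on $[J/2,\infty)$. Then $H(y)\ge y^2/8$ for $y>J$. Since $\partial_\tau\phi_\tau=\log2\cdot\operatorname{div}(s\phi_\tau)$, integration by parts gives
$$\frac d{d\tau}\int H(F_\tau)\,d\ell=-\log2\int H''(F_\tau)\,(\nabla\phi)_\tau[Q]\cdot(s\phi)_\tau[Q]\,d\ell.$$
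The components of $\nabla\phi$ and $s\phi$ are admissible, and they remain so after a dilation by a factor in $[1,2]$.

Let $h=\lfloor\frac1{2q}\log_2J\rfloor$. For $\tau\le h$ we have $F_\tau\lesssim\sqrt J$, so $H(F_\tau)=0$. For $h\le\tau\le t$, put $\tau'=\lfloor\tau\rfloor-h$. By \eqref{phi}, $H''(F_\tau)\ne0$ implies $F_{\tau'}\ge2\e\sqrt J$. So $H''(F_\tau)\le g^2$, where $g=1-\chi(F_{\tau'}/(\e\sqrt J))$. By Proposition \ref{var} and \eqref{trans}, the derivative is
$$\lesssim\bP(F_{\tau'}\ge\e\sqrt J)+t^32^{-\e h}\fh(Q)\lesssim t^3J^{-\e}\fh(Q).$$
Integrate in $\tau$.
\end{proof}

For the rest of this section $n\to\infty$, and
$$h=\lceil(\log n)^2\rceil,\qquad L=h^2.$$
The symbols $o(\cdot)$ are uniform over integers $0\le t\le n$, and over cubes $Q$ with $\fh(Q)$ bounded. Put
$$\Delta=F_{t+L}-F_t,\qquad w^P=F^P_{t+L}-F^P_{t+h},\qquad w=w^Q.$$
By Lemma \ref{energy}, $\|w\|_2^2\lesssim L$ and $\|\Delta-w\|_2^2\lesssim h=o(L)$.

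The kernel $\psi=\phi_{t+L}-\phi_{t+h}$ is a sum of dilates of the admissible kernel $\phi_1-\phi_0$, and
$$\psi*\check\psi=\Phi_{t+L}-\Phi_{t+h}+2(\phi_{t+h}-\phi_{t+L})*\phi_{t+h}.$$
The last term is a dilate of an admissible kernel. So $c(\psi*\check\psi)=2b(L-h)+O(1)$ by \eqref{twob}. For weights $g_P$ and $g$ as in Proposition \ref{var}, we obtain
\begin{align}
\int\Big(\sum_Pg_Pw^P\Big)^2d\ell&=2bL\sum_P\int g_P^2\,d\bP_P+o(L),\label{block}\\
\int g^2\Delta^2\,d\ell&=2bL\int g^2\,d\bP+o(L).\label{block2}
\end{align}

\begin{lem}\label{spike}
Fix $0<\eta<1$. For $t\le t'\le t+L$,
$$\fh(Q)^{-1}\,\|(F_{t'}-n^\eta F_t)_+\|_2^2\to0,$$
uniformly over all $Q$.
\end{lem}

\begin{proof}
Put $J=n^\eta/2$. For a cube $P$ of level $t$, let
$$f_P=(F_{t'}^P-JF_t^P)_+,\qquad\bar f_P=f_P*\phi_t.$$
By \eqref{phi}, $\bar f_P\lesssim F_t^P$. So for large $n$ we have $F_{t'}\le n^\eta F_t+\sum_P(f_P-\bar f_P)$, and it suffices to bound the $L^2$-norm of this sum.

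By \eqref{phi}, $f_P$ vanishes unless $|s-\pi_mz_P|\lesssim2^{-t}$, and there $F_t^P\gtrsim1$. Thus
\begin{equation}\label{fP}
f_P\le F^P_{t'}\,\one\{F^P_{t'}>\e J\}.
\end{equation}
The function $f_P-\bar f_P$ is $2^{CL}$-localized on $P$, and its integral in $s$ is zero for every $m$. Expand the square of the sum. If $C_1$ is a large integer, then by Corollary \ref{indep} the pairs with $|z_P-z_{P'}|\ge2^{C_1L-t}$ contribute $O(2^{-L})$.

For the other pairs, pass to their ancestors $Q'$ of level $\max(0,t-C_1L)$. Each $Q'$ is paired with boundedly many others. By \eqref{fP}, Lemma \ref{tail} and Lemma \ref{height}, these pairs contribute
$$\lesssim\sum_{Q'}\Big\|\sum_{P\subset Q'}f_P\Big\|_2^2\le\sum_{Q'}\int_{F_{t'}^{Q'}>\e J}(F^{Q'}_{t'})^2\,d\ell\lesssim L^4J^{-\e}\fh(Q).$$
Since $L$ is a power of $\log n$, the lemma follows.
\end{proof}

Let
$$\Psi_t(\lambda)=\int(1-e^{-\lambda F_t})\,d\ell.$$
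In Taylor's formula for $\Psi_{t+L}-\Psi_t$, the first order term is $O(\lambda^2)$ by Lemma \ref{energy}. Hence
\begin{equation}\label{taylor}
\Psi_t(\lambda)-\Psi_{t+L}(\lambda)=\lambda^2\int\Delta^2\int_0^1(1-\theta)e^{-\lambda(F_t+\theta\Delta)}\,d\theta\,d\ell+O(\lambda^2).
\end{equation}

\begin{lem}\label{growth}
For every small $\eta>0$, we have $\bP(F_n\le n^{1-3\eta})=o(1)$.
\end{lem}

\begin{proof}
Let $\lambda=n^{\eta-1}$ and $g=\chi(F_t/n^{1-2\eta})$. On the set where $F_{t+L}>2n^\eta F_t$ we have $|\Delta|\le2(F_{t+L}-n^\eta F_t)_+$. By Lemma \ref{spike}, the integral of $\Delta^2$ over this set is $o(1)$. On the rest of $\{g>0\}$, both $F_t$ and $F_{t+L}$ are at most $4/\lambda$. So \eqref{taylor} and \eqref{block2} give
$$\Psi_t(\lambda)-\Psi_{t+L}(\lambda)\ge\e\lambda^2L\big(\bP(F_t\le n^{1-2\eta})-o(1)\big).$$
Sum over the multiples $t$ of $L$ up to $n$. Since $\Psi_0(\lambda)\lesssim\lambda$ and $\lambda n\to\infty$, there is some $t\le n$ with $\bP(F_t\le n^{1-2\eta})=o(1)$.

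To pass from $t$ to $n$, put $J=n^{1-3\eta}$ and
$$K_\tau=\int\min(F_\tau,J)\,d\ell=\iint\min\Big(1,\frac J{F_\tau(m,s+y)}\Big)\phi_\tau(y)\,dy\,d\bP(m,s).$$
The second inequality in \eqref{phi} shows that $K_t=o(1)$ and that $\bP(F_n\le J)\lesssim K_n$. Finally $F_n*\phi_t\lesssim F_t$, so Jensen's inequality gives $K_n\lesssim K_t$.
\end{proof}

\subsection{The Lindeberg condition}

\begin{prop}\label{lind}
For $n^{0.95}\le t\le n$, we have $\int_{|\Delta|>n^{0.98}}\Delta^2\,d\ell=o(L)$.
\end{prop}

\begin{proof}
Let $l=\lfloor n^{0.9}\rfloor$, and let $C_2$ be a large integer. Let $P$ run over the cubes of level $t-l$, and let $P^*$ be the ancestor of $P$ of level $\tau=t-(C_2+1)l\ge0$. Define
\begin{gather*}
\alpha_P(m)=\chi\left(\frac{\|w^P(m,\cdot)\|_2^2}{n^{0.01}\nu(P)}\right),\\
g_P=\alpha_P\cdot\Big(1-\chi\Big(\frac{F_t^P}{n^{0.85}}\Big)\Big)\,\chi\Big(\frac{F_t^{P^*}}{n^{0.95}}\Big)\,\chi\Big(\frac{F_t}{n^{1.01}}\Big).
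\end{gather*}
We claim that $\sum_P\bP_P(g_P\ne1)=o(1)$. For the first factor this follows from $\|w^P\|_2^2\lesssim L\nu(P)$ and Markov's inequality. For the last two it follows from \eqref{trans}. For the second, apply Lemma \ref{growth}, with $l$ in place of $n$, to the cubes with $\fh(P)\le K$. The other cubes have total mass $O(\fh(Q)/K)$ by Lemma \ref{height}, and $K$ is arbitrary.

Put $S=\sum_Pg_Pw^P$. By the claim and \eqref{block} with the weights $1-g_P$, we have $\|\Delta-S\|_2^2=o(L)$. Also
$$\Delta^2\one_{|\Delta|>2J}\le4(\Delta-S)^2+4S^2\one_{|S|>J}.$$
So it suffices to show that
\begin{equation}\label{goal}
\int_{|S|>n^{0.97}}S^2\,d\ell=o(1).
\end{equation}

Call $P$ and $P'$ distant if $|z_P-z_{P'}|\ge2^{-\tau}$, and put
$$Z=\sum_{P,P'\text{ distant}}(g_Pw^P)^2(g_{P'}w^{P'})^2.$$
The function $\alpha_P(w^P)^2$ dominates $(g_Pw^P)^2$. It is $2^{Cl}$-localized on $P$, with $C$ independent of $C_2$. Its integral in $s$ is at most $2n^{0.01}\nu(P)$ for every $m$. If $C_2$ is large, Corollary \ref{indep} and \eqref{reg} give
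\begin{equation}\label{Z}
\int Z\,d\ell\lesssim n^{0.02}\sum_{P,P'\text{ distant}}\frac{\nu(P)\nu(P')}{|z_P-z_{P'}|^q}+1\lesssim n^{1.02}.
\end{equation}

Now fix $\ell$. Since $\sum_PF_t^P=F_t$, at most $2n^{0.16}$ of the numbers $g_P(\ell)$ are nonzero. Let $P_0$ maximize $|g_Pw^P|$ at $\ell$. Every $P$ distant from $P_0$ has $|g_Pw^P|\le Z^{1/4}$. The other cubes lie in boundedly many cubes $P^*$ of level $\tau$. Each of these contributes at most $F^{P^*}_{t+L}+F^{P^*}_{t+h}$ to $|S|$, and contributes nothing unless $F_t^{P^*}\le2n^{0.95}$. Therefore
$$|S|\lesssim n^{0.16}Z^{1/4}+n^{0.96}+R,\qquad R^2=\sum_{P^*}\ \sum_{t'\in\{t+h,\,t+L\}}\big(F_{t'}^{P^*}-n^{0.01}F_t^{P^*}\big)_+^2.$$
By Lemmas \ref{spike} and \ref{height}, $\int R^2\,d\ell=o(1)$. Where $|S|>n^{0.97}$, either $|S|\lesssim R$ or $S^2\le n^{-1.94}S^4\lesssim n^{-1.3}Z$. Together with \eqref{Z}, this proves \eqref{goal}.
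\end{proof}

\subsection{Proof of Theorem \ref{yaglom}}
Fix $y>0$, and let $0<\lambda\le y/n$ and $n^{0.95}\le t\le n$. We have $|e^{-\lambda(F_t+\theta\Delta)}-e^{-\lambda F_t}|\le\min(1,\lambda|\Delta|)$. By Proposition \ref{lind}, the double integral in \eqref{taylor} is therefore $\frac12\int e^{-\lambda F_t}\Delta^2\,d\ell+o(L)$. By \eqref{block2} and Lemma \ref{energy}, this equals
$$bL\int e^{-\lambda F_t}\,d\bP+o(L)=bL\,\Psi_t'(\lambda)+o(L).$$
Moreover $|\Psi_t'|\lesssim1$ and $|\Psi_t''|\le\|F_t\|_2^2\lesssim n$. Hence
$$\Psi_{t+L}(\lambda)=\Psi_t(\lambda)-bL\lambda^2\Psi_t'(\lambda)+o(L/n^2)=\Psi_t\Big(\frac\lambda{1+bL\lambda}\Big)+o(L/n^2).$$
Choose $t_0\in[n^{0.95},n^{0.95}+L]$ congruent to $n$ modulo $L$, and iterate from $n$ down to $t_0$. Since $\Psi_{t_0}(\lambda)=\nu(Q)\lambda+O(t_0\lambda^2)$, we get
$$n\Psi_n(y/n)\longrightarrow\nu(Q)\,\frac y{1+by}.$$
These functions of $y$ are concave, so their derivatives converge as well:
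$$\frac1{\nu(Q)}\int e^{-yF_n/n}F_n\,d\ell\longrightarrow\frac1{(1+by)^2}.$$
The right side is the Laplace transform of $b(E_1+E_2)$. \qed

\section{Recurrence of the BR measure and the limit law for one function}
Let $\omega(z)=\omega_0(z_U)\omega_1(\pi z)$ be a product of two even probability densities. If $\delta=q$, we take $\omega_0$ Gaussian and $\omega_1=\phi$. If $\delta>q$, we take both continuous with compact support. Put
$$f_0(x)=\nu_x(\omega),\qquad m_0=f_0\,\BR.$$
By \eqref{palm2}, $m_0$ is the law of $xn_w$, where $x$ has law $\BMS$ and $w$ is independent of $x$ with density $\omega$. In particular $\BR(f_0)=1$. Writing $v=\pi w$, and $\one_T$ for the indicator function of the ball of radius $T$ in $\R^k$, we have
\begin{equation}\label{ST}
S_Tf_0(xn_w)=\int(\one_T*\omega_0)(z_U-w_U)\,\omega_1(\pi z-v)\,d\nu_x(z).
\end{equation}

\subsection{The case $\delta=q$}

\begin{prop}\label{crit}
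The limit laws of Theorem \ref{general}(1) hold for $f_0$ under $m_0$.
\end{prop}

\begin{proof}
Let $W_T=\int_{|z|\le T}\phi(\pi z-v)\,d\nu_x(z)$. Taking expectations in $x$ and $v$ turns the measure $\phi(\pi z-v)\,d\nu_x$ into $\Phi(\pi z)\,d\bar\nu$. So \eqref{ST} and \eqref{mean} give
\begin{equation}\label{W}
\begin{gathered}
\mathbb E\,|S_Tf_0(xn_w)-W_T|=O(1),\qquad\mathbb E\,(W_{2T}-W_T)=O(1),\\
\mathbb E\,W_T\sim2c_\G\log T.
\end{gathered}
\end{equation}
It thus suffices to treat $W_T$ for $T=2^n$. By \eqref{equiv} and the $A$-invariance of $\BMS$, this variable has the same law as
$$Z_n(x,v)=\int_{|z|\le1}\phi_n(\pi z-2^{-n}v)\,d\nu_x(z).$$

Fix $x\in\Omega$ and a cube $Q\subset\Lambda_x$ of diameter less than one. Let $z,m,v$ be independent, with laws $\nu_Q/\nu(Q)$, $dm$ and $\phi(v)\,dv$. Then $\ell=(m,\pi_mz+2^{-n}v)$ has law $F_n^Q\,d\ell/\nu(Q)$, and
$$Z_n(xn_zm,v)=F_n^Q(\ell)+\int_{B(z,1)\setminus Q}\phi_n\big(\pi_m(z'-z)-2^{-n}v\big)\,d\nu(z').$$
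Almost every $z$ is at positive distance from $\Lambda_x\setminus Q$. For such $z$, the expectation of the last term in $(m,v)$ is bounded in $n$, by \eqref{trans}. So Theorem \ref{yaglom}, after rescaling, shows that $Z_n(xn_zm,v)/n\to b(E_1+E_2)$ in distribution.

Every density in $L^1(\nu_x)$ can be approximated by combinations of indicator functions of small cubes. By \eqref{mix}, the same limit law therefore holds for $Z_n(x,v)/n$ when $x$ has law $\BMS$. Since $bn=c_\G\log T$, the first assertion follows.

Now let $k=1$. The same reductions apply to the two half-orbits. They correspond to the parts $F^+$ and $F^-$ of $F_n^Q(\ell)$ which come from the points $z'$ with $(m^{-1}z')_U>(m^{-1}z)_U$ and with $(m^{-1}z')_U<(m^{-1}z)_U$. Given $\ell=(m,s)$, the point $z$ has law $\phi_n(s-\pi_mz)\,d\nu_Q(z)/F_n^Q(\ell)$. So $F^-/F_n^Q(\ell)$ is the conditional distribution function of $(m^{-1}z)_U$, evaluated at that variable. For almost every $m$ this distribution has no atoms, by Fubini's theorem, because $\nu$ has none. Hence $V=F^-/F_n^Q(\ell)$ is uniform on $[0,1]$ and independent of $\ell$. Finally, for such a $V$ independent of $(E_1,E_2)$, the pair $(E_1+E_2)(1-V,V)$ has the law of $(E_1,E_2)$.
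\end{proof}

\subsection{The case $\delta>q$}

\begin{prop}\label{super}
Let $\delta>q$ and $|\BMS|=1$. For $\BMS$-almost every $x$ and every $v\in\R^q$, the measures $T^q\omega_1(T\pi z-v)\,d\nu_x(z)$ converge vaguely as $T\to\infty$. The limit is a Radon measure $\varsigma_x$ on $\R^k$, independent of $v$, called the slice of $\nu_x$. The variable $Y=\varsigma_x(B(0,1))$ is almost surely positive, and $S_Tf_0/T^{\delta-q}\to Y$ in distribution under $m_0$.
\end{prop}

\begin{proof}
By Theorem \ref{known}(3), $\nu_x$ is a countable sum of measures of finite $q$-energy. By the projection theorem \cite[Theorem 9.7]{Ma}, for almost every $m$ the measures $\pi_{m*}(\zeta\nu_x)$, $\zeta\in C_c(\R^d)$, are absolutely continuous. Fix such an $m$ and a function $\zeta\ge0$. For $\nu_x$-almost every $z$, the point $\pi_mz$ is a Lebesgue point of the density, and the density is positive there if $\zeta(z)>0$. Let $\zeta$ run through a countable dense family. We obtain the vague convergence for the frame $xn_zm$, with $0$ in the support of the limit. By \eqref{mix}, this holds for $\BMS$-almost every frame.

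By \eqref{equiv}, $\varsigma_{xa_r}$ is a multiple of a dilate of $\varsigma_x$. A Radon measure charges only countably many spheres centered at $0$. So, by $A$-invariance, the unit sphere is almost surely $\varsigma_x$-null. By \eqref{ST} and $A$-invariance, $S_Tf_0(xn_w)/T^{\delta-q}$ has the same law as
$$\int(\one_T*\omega_0)(Tz_U-w_U)\,T^q\omega_1(T\pi z-v)\,d\nu_x(z).$$
The first factor lies between the indicator functions of $|z_U|\le1-C/T$ and $|z_U|\le1+C/T$. So this integral tends to $Y$ almost surely.
\end{proof}

\section{Additional invariance and proof of the main theorem}

\subsection{Ergodicity}

\begin{prop}\label{erg}
In both cases of Theorem \ref{general}, $U$ is conservative and ergodic for $\BR$.
\end{prop}

\begin{proof}
By Propositions \ref{crit} and \ref{super}, $\int_{\R^k}f_0(xn_u)\,du=\infty$ for $m_0$-almost every $x$. This holds $\BR$-almost everywhere: for $\delta=q$ because $f_0>0$, and for $\delta>q$ by Theorem \ref{known}(2).

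Let $B$ be a Borel set, and let $B_R$ be the set of $x\in B$ with $xn_u\notin B$ for all $|u|>R$. Each $U$-orbit spends time $O(R^k)$ in $B_R$. So $\int_{B_R}\int_{\R^k}f_0(xn_u)\,du\,d\BR\lesssim R^k$, and $B_R$ is null. This proves conservativity.

It remains to prove ergodicity for $\delta=q$. Let $H$ be a bounded $U$-invariant Borel function. Then $H(xn_zm)$ depends on $z$ only through $\pi_mz$. Let $M_\rho$ be the ball of radius $\rho$ about the identity in $M$, and put
$$D_\rho(x)=\frac1{|M_\rho|}\int_{M_\rho}\int_{\R^q}|H(xn_vm)-H(xn_v)|\,\phi(v)\,dv\,dm.$$
Since $\BR$ is $NM$-invariant, Lebesgue's differentiation theorem on $M$ and dominated convergence show that $D_\rho\to0$ almost everywhere as $\rho\to0$. By Egorov's theorem and conservativity, for almost every $x$ there is a sequence $u\to\infty$ in $\R^k$ along which $D_{1/|u|}(xn_u)\to0$. We may assume that $u/|u|$ tends to a unit vector $e$.

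For $m\in M_{1/|u|}$, let $y=y(m,u)\in\R^q$ be the solution of $\pi_my=\pi_mu$. Then $|y|=O(1)$, and
$$H(xn_un_vm)=H(xn_{v+y}m),\qquad H(xn_un_v)=H(xn_v).$$
Therefore the average over $m\in M_{1/|u|}$ of
$$\int_{\R^q}|H(xn_{v+y})-H(xn_v)|\,\phi(v)\,dv$$
is $O(D_{1/|u|}(x)+D_{1/|u|}(xn_u))$, which tends to $0$. Write $m=\exp(Z/|u|)$, with $Z$ in the unit ball of $\mathfrak{so}(d)$. Then $y\to-\pi(Ze)$, and these vectors fill a neighborhood of $0$ in $\R^q$. The last displayed integral is continuous in $y$, so it vanishes on that neighborhood.

Hence $z\mapsto H(xn_z)$ is essentially constant for almost every $x$. By Theorem \ref{known}(1), $H$ is essentially constant.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
Let $a(T)$ be $\log T$ if $\delta=q$, and $T^{\delta-q}$ otherwise. We first change the initial distribution, by Eagleson's argument (see \cite[Section 3.6]{Aa}).

If $X_T\le X'_T$ have the same finite limit law, then $X'_T-X_T\to0$ in probability. So for each $R>0$,
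$$(S_{T+R}f_0-S_{T-R}f_0)/a(T)\to0$$
in $m_0$-probability. By ergodicity, countably many $U$-translates of $\{f_0>0\}$ cover almost all of $X$. So the same convergence holds in measure on every set of finite measure.

It follows that, for a bounded Lipschitz function $g$, every weak$^*$ limit point of $g(S_Tf_0/a(T))$ in $L^\infty(\BR)$ is $U$-invariant. It is thus constant, and the constant is determined by Proposition \ref{crit} or \ref{super}. So the limit law for $f_0$ holds under every absolutely continuous probability measure. When $k=1$, the same argument applies to the pair of one-sided integrals, since translation by $u$ changes each of them by at most $2|u|$ in $L^1(\BR)$.

Finally, the ratio ergodic theorem for essentially free, ergodic $\R^k$-actions \cite{Ho} gives $S_Tf/S_Tf_0\to\BR(f)$ almost everywhere, for every $f\in L^1(\BR)$. Hopf's ratio theorem gives the same for the one-sided integrals. This proves Theorem \ref{general}, and with it Theorem \ref{main}. \qed

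\subsection{Proof of Corollary \ref{cor}}
By \eqref{W}, the $m_0$-mean of $S_Tf_0/\log T$ tends to $2c_\G$, which is the mean of its limit law. So these nonnegative variables are uniformly integrable as $T\to\infty$. The function $f_0$ is positive and lower semicontinuous, so a multiple of it dominates $\one_{B_1}$ and $\one_{B_2}$. Hence $(\log T)^{-1}\int_0^T\one_{B_2}(xu_t)\,dt$ is uniformly integrable on $B_1$, and (1) follows from Theorem \ref{main}.

For (2), the variables $S_{rT}f_0/\log T\le S_Tf_0/\log T$ have the same positive limit law, so their ratio tends to $1$ in probability. The ratio ergodic theorem transfers this to $f$. \qed

\end{document}
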